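\documentclass[10pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\OO{{\mathcal O}}
\def\mult{\operatorname{mult}}
\def\ch{\operatorname{ch}}
\def\dv{\operatorname{div}}
\def\tp{\mathrm{top}}

\title[The restriction problem for algebraic hypersurfaces]{On the restriction problem for algebraic hypersurfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use intersection theory in positive characteristic to prove the optimal $L^\infty\to L^{\frac{2d}{d-1}}$ Fourier extension estimate for every hypersurface in $\F_q^d$ with nondegenerate Gauss map, in all dimensions, degrees and characteristics. If the Gauss map has bounded fibres, we obtain the diagonal endpoint estimate. The main step is a sharp weighted $L^2$ inequality, which is an analytic form of B\'ezout's theorem.
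\end{abstract}

\maketitle

\section{Introduction}

Let $F=\F_q$ be a finite field, $\bar F$ its algebraic closure, and $V=F^d$, $d\ge2$. Given a polynomial $P$ over $F$ in $d$ variables, of degree at most $m$, where $m\ge 2$, consider the hypersurface
$$
S=\{\xi\in F^d:\ P(\xi)=0\}.
$$
The extension problem, posed in this setting by Mockenhaupt and Tao \cite{MT}, asks for which $p,r$ the inverse Fourier transform maps $L^p(S)$ to $L^r(V)$ with a norm bounded independently of $q$. If $|S|\sim q^{d-1}$, then Plancherel's identity and H\"older's inequality, applied to the constant function on $S$, force
$$
r\ge\frac{2d}{d-1}.
$$
The restriction conjecture in its basic form predicts that for curved hypersurfaces and bounded data this condition is sufficient. In this paper we prove it, endpoint included. Curvature is measured by the \emph{Gauss map} $\xi\mapsto[\nabla P(\xi)]\in\PP^{d-1}$, defined at the smooth $\bar F$-points of the hypersurface, and all we ask is that its image have dimension $d-1$.

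Under optimal Fourier decay, the Stein--Tomas argument gives $r\ge\frac{2(d+1)}{d-1}$. For $d\ge3$ the improvements on it that we have found in the literature concern quadrics. For the paraboloid in $F^3$, with $-1$ not a square, Mockenhaupt and Tao proved an $L^2\to L^r$ estimate for $r>\frac{18}5$. Over prime fields Rudnev and Shkredov \cite{RS} reached $\frac{32}9$, and showed that the underlying reduction to additive energy cannot pass $\frac{10}3$. Lewko has since obtained $r>\frac{176}{51}$ \cite{LewB}, and then $r>\frac{10}3$ \cite{LewST} from a sharp Szemer\'edi--Trotter theorem; see also Miao and Xie \cite{MX}. In even dimensions the best possible exponent from $L^2$, namely $\frac{2(d+2)}d$, is obtained in \cite{RS}, \cite{IKL}, \cite{LewB} for paraboloids and by Pham and Xue \cite{PX} for spheres. Affine subspaces of $S$ obstruct further progress from $L^2$. Lewko \cite{LewK} got past this obstruction for some quadrics in odd dimensions by using the Kakeya maximal theorem of Ellenberg, Oberlin and Tao \cite{EOT}. All these exponents exceed $\frac{2d}{d-1}$. The proofs also depend on explicit Gauss or Kloosterman sums, for which a general $P$ offers no substitute.

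We use neither exponential sums nor energy bounds. Instead we make Dvir's polynomial method \cite{Dvir} act on the extension operator itself. In the Kakeya problem that method rests on the following fact: a polynomial of degree $\delta$ has at most $\delta$ zeros on a line, provided that its leading form does not vanish in the direction of the line. Theorem \ref{t:bezout} says that the same holds, up to the factor $m$, when the line is replaced by $|u|^2$, with $u$ any function whose spectrum lies on $S$. We prove it by writing the difference of the two sides as the self-intersection number of an algebraic cohomology class. The sign of such a number is predicted by Grothendieck's standard conjecture of Hodge type \cite{Gro}. For divisors this is the Hodge index theorem, and for abelian varieties see \cite{Anc} and the preprint \cite{OAI}. These results do not cover our varieties, which are singular and of dimension $2d$, so we prove the required semidefiniteness directly, as Lemma \ref{l:sign}.

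We use the counting measure on $V$, and the measure $d\sigma$ giving mass $q^{1-d}$ to each point of $S$. With $e$ a nontrivial additive character of $F$, put
$$
(fd\sigma)^\lor(x)=q^{1-d}\sum_{\xi\in S}f(\xi)e(x\cdot\xi).
$$
For a nonzero polynomial $Q$, we write $Q_\tp$ for its leading form and $\mult_xQ$ for its order of vanishing at $x$. The constants implied by $\ll$, $\sim$ and $O(\,)$ depend on $d$ and $m$ only.

We prove the following two theorems.

\begin{theorem}\label{t:rest}
{\rm(i)} Let $P$ be absolutely irreducible, and let the image of its Gauss map have dimension $n-1\ge1$. Then for every function $f$ on $S$,
$$
\|(fd\sigma)^\lor\|_{L^{\frac{2n}{n-1}}(V)}\ll\|f\|_{L^\infty(S)}.
$$
In particular, if $n=d$, the extension operator is bounded from $L^\infty$ to $L^r$ exactly when $r\ge\frac{2d}{d-1}$.

{\rm(ii)} Let $P$ be any polynomial whose gradient does not vanish on $S$ and takes each direction at no more than $M$ points of $S$. Then
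$$
\|(fd\sigma)^\lor\|_{L^{\frac{2d}{d-1}}(V)}\ll M^{\frac1{2d}}\,\|f\|_{L^{\frac{2d}{d-1}}(S,d\sigma)}.
$$
\end{theorem}

\begin{theorem}\label{t:bezout}
Let $Q\in\bar F[x_1,\ldots,x_d]$ be nonzero of degree $\delta$. Let $u(x)=\sum_{\xi\in S}f(\xi)e(x\cdot\xi)$, where $Q_\tp(\nabla P(\xi))\ne0$ whenever $f(\xi)\neq0$. Then
\begin{equation}\label{e:bezout}
\sum_{x\in V}\mult_xQ\;|u(x)|^2\le\frac{m\delta}q\sum_{x\in V}|u(x)|^2.
\end{equation}
\end{theorem}

Cylinders show that the exponent in Theorem \ref{t:rest}(i) cannot be lowered for any $n$. Part (ii) applies with $M\ll1$ to paraboloids and spheres of nonzero radius in odd characteristic, and to $a_1\xi_1^m+\ldots+a_d\xi_d^m=1$ when $ma_1\cdots a_d\ne0$ in $F$. It also applies to the graph of any nonlinear polynomial whose leading form has no nonzero critical point over $\bar F$. In these cases, interpolation with the $L^1\to L^\infty$ bound gives the $L^p\to L^r$ estimate whenever $r\ge\frac{2d}{d-1}$ and $r\ge\frac{d+1}{d-1}p'$. If $S$ contains an affine subspace of dimension $\frac{d-1}2$, its characteristic function shows that this range is exact.

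Equality holds in \eqref{e:bezout} for $P=\prod_{j=1}^m(\xi_1-c_j)$ with distinct $c_j\in F$, $Q=x_1$ and $u=\sum_je(c_jx_1)$. The hypothesis on $Q_\tp$ is needed: take $P=\xi_1\xi_2-\xi_3$, $Q=x_1$ and $f$ the characteristic function of the $\xi_1$-axis.

\section{Preliminaries}

This section is needed for Theorem \ref{t:bezout} only. Varieties are taken over an algebraically closed field. We write $H^*$ for \'etale cohomology with $\QQ_\ell$-coefficients, $\ell$ different from the characteristic, and $H^*_Z$ for cohomology with support in $Z$. Tate twists are omitted, and a line bundle or Cartier divisor also denotes its first Chern class. We use the following standard facts.

(a) If $X$ is affine, the cohomology of any constructible sheaf on $X$ vanishes in degrees above $\dim X$ (Artin, \cite[XIV]{SGA}).

(b) An effective Cartier divisor $D\subset X$ has a class $[D]\in H^2_D(X)$. Multiplication by it is the Gysin map $H^i(D)\to H^{i+2}_D(X)$, which commutes with pullback. In particular $D\cdot a=0$ whenever $a|_D=0$. If $X$ and $D$ are smooth over a common base, the Gysin map is an isomorphism, also \'etale locally. More generally, a closed subscheme $Z\subset X$ of codimension $k$, with $X$ and $Z$ smooth over a common base, has a class in $H^{2k}_Z(X)$ (relative purity, \cite[XVI]{SGA}).

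(c) Every integral projective variety is the image of a smooth one under a generically finite projective morphism (de Jong \cite{dJ}).

(d) Let $X$ be smooth and projective, and let $b:X\to X'$ be a morphism to a projective variety. Then $Rb_*\QQ_\ell$ is a direct sum of shifted perverse sheaves $\mathcal P$, and for each of them an ample class $\omega$ on $X'$ induces isomorphisms $\omega^j:H^{-j}(X',\mathcal P)\to H^j(X',\mathcal P)$, $j\ge 0$. These are the decomposition and hard Lefschetz theorems \cite[5.4.5, 5.4.10]{BBD}. They pass from the closure of a finite field to any algebraically closed field by specialisation \cite[Section 6]{BBD}.

We need (d) only through the next lemma, which is in the spirit of de Cataldo and Migliorini \cite{dCM}.

\begin{lemma}\label{l:HL}
Let $X$ be smooth and projective of dimension $2r+1$. Let $\lambda,\varphi$ be globally generated line bundles, and let $\varepsilon>0$ be rational. If $a\in H^{2r}(X)$ and $(\lambda+\varepsilon\varphi)a=0$, then $\int_X\varphi a^2=0$.
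\end{lemma}

\begin{proof}
The two bundles define a morphism $b$ to a product $X'$ of two projective spaces, and $\lambda+\varepsilon\varphi$ is the pullback of an ample rational class $\omega$. Write $Rb_*\QQ_\ell[2r+1]=\bigoplus_i\mathcal P_i[-i]$, so that $a\in\bigoplus_iH^{-1-i}(X',\mathcal P_i)$. By (d), $\omega$ is injective on the summands with $i\ge0$. Hence $a$ belongs to the cohomology of $\mathcal K=\bigoplus_{i<0}\mathcal P_i[-i]$, and so does $\varphi a$. On $\mathcal K$ the Poincar\'e pairing is given by a morphism from $\mathcal K$ to its Verdier dual. The source lies in negative perverse degrees and the target in positive ones, so this morphism is zero.
\end{proof}

\section{Proof of Theorem \ref{t:rest}}

In this section we assume Theorem \ref{t:bezout}. The use of multiplicities, random linear maps and level sets follows the proof of the Kakeya maximal theorem in \cite{EOT}. The extra work is needed because different frequencies interfere.

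Let $2\le n\le d$, and fix a linear surjection $\pi:F^d\to F^n$. Let $f$ be supported where $\pi\nabla P\ne0$, and call $\theta(\xi)=[\pi\nabla P(\xi)]\in\PP^{n-1}(F)$ the \emph{direction} of $\xi$. For a set $\Omega$ of directions put
$$
u_\Omega(x)=\sum_{\theta(\xi)\in\Omega}f(\xi)e(x\cdot\xi),\qquad \nu(\Omega)=\sum_{\theta(\xi)\in\Omega}|f(\xi)|^2,
$$
and let $u$ be the sum over all $\xi$. We also view $\nu$ as a function on directions. Norms $\|\cdot\|_p$ refer to counting measure. For $w:F^n\to[0,\infty)$ define a seminorm by
$$
[g]_w^2=q^{1-d}\sum_{x\in V}w(\pi x)|g(x)|^2.
$$
Plancherel's identity reads $[u_\Omega]_1^2=q\,\nu(\Omega)$.

\begin{lemma}\label{l:dir}
Let $C=4n$. Suppose that $w\ge0$ and $A,K>0$ satisfy $C\|w\|_n\le K\le qA/C$. Then there is a set $\Omega$ of directions with
$$
|\Omega|\ll\frac{q^{n-2}\|w\|_n^n}{AK^{n-1}},
$$
such that $[u_{\Omega'}]^2_{w1_{\{w\ge A\}}}\le mK\nu(\Omega')$ for every $\Omega'$ disjoint from $\Omega$.
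\end{lemma}

We postpone the proof to the end of the section, and first draw the consequences.

\begin{corollary}\label{c:nu}
With $n'=\frac n{n-1}$, one has $\;\|u\|_{2n'}^2\ll q^{d-1+\frac1{n'}}\|\nu\|_{n'}$.
\end{corollary}

\begin{proof}
Put $I=q^{1/n'}\|\nu\|_{n'}$. By H\"older's inequality,
\begin{equation}\label{e:hold}
\nu(\Omega)\le\big(q^{1-n}|\Omega|\big)^{\frac1n}I.
\end{equation}
A weight on $V$ is dominated by its maximum $w$ over the fibres of $\pi$, and $\|w\|_n$ is at most the $\ell^n$ norm of the weight. So by duality it suffices to show that $[u]_w^2\ll I$ when $\|w\|_n=1$.

For $i\ge0$ let $A_i=C^22^i/q$ and $E_i=\{A_i\le w<A_{i+1}\}$, so that $\sum_iA_i^n|E_i|\le1$. The set $\{w<A_0\}$ contributes $O(I)$ by Plancherel's identity and \eqref{e:hold}.

Apply Lemma \ref{l:dir} with $K=C$ and $A=A_i$. This gives sets $\Omega_i$ with $|\Omega_i|\ll2^{-i}q^{n-1}$. After replacing $\Omega_i$ by $\bigcup_{j\ge i}\Omega_j$ we may assume that they decrease. Let $\Omega_{-1}=\PP^{n-1}(F)$. Over $E_i$ we write
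$$
u=\sum_{j=0}^iu_{\Omega_{j-1}\setminus\Omega_j}+u_{\Omega_i}.
$$
The $j$-th term occurs only where $w\ge A_j$. By the lemma and \eqref{e:hold}, its squared seminorm there is $\ll\nu(\Omega_{j-1})\ll2^{-j/n}I$. These terms are therefore summed by the triangle inequality, and it remains to prove
\begin{equation}\label{e:rem}
\sum_iA_i\,[u_{\Omega_i}]^2_{1_{E_i}}\ll I.
\end{equation}

Since $|E_i|^{1/n}\le A_i^{-1}$, Lemma \ref{l:dir} applies to $1_{E_i}$ with $A=1$ and $K=2^{-l}q/C$, for each $0\le l\le i$. It gives sets $\Omega_{i,l}$ with $|\Omega_{i,l}|\ll2^{l(n-1)}|E_i|/q$. Partition $\Omega_i$ into classes $\Omega'_{i,l}$, according to the least $l$ for which a direction lies in $\Omega_{i,l}$, with $l=i+1$ if there is none. Then
$$
A_i\,[u_{\Omega'_{i,l}}]^2_{1_{E_i}}\ll2^{i-l}\nu(\Omega'_{i,l}).
$$
For $l=0$ this is Plancherel's identity, and for $l\ge1$ it holds because $\Omega'_{i,l}$ misses $\Omega_{i,l-1}$. The classes with $l=i+1$ contribute $\ll\sum_i\nu(\Omega_i)\ll I$ to \eqref{e:rem}. By the Cauchy--Schwarz inequality in $l$ and H\"older's inequality, the others contribute
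$$
\ll\sum_{l\ge0}2^{\frac l{2n}-l}\sum_{i\ge l}2^i\nu(\Omega_{i,l})\le\|\nu\|_{n'}\sum_{l\ge0}2^{\frac l{2n}-l}\Big\|\sum_{i\ge l}2^i1_{\Omega_{i,l}}\Big\|_n.
$$
A sum of distinct powers of two is at most twice its largest term. So the $n$-th power of the last norm is $\ll\sum_i2^{in}|\Omega_{i,l}|\ll2^{l(n-1)}q^{n-1}$. The total is $\ll I\sum_l2^{-l/(2n)}$, which proves \eqref{e:rem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rest}]
Suppose that each direction is taken at most $Mq^{d-n}$ times on the support of $f$. By H\"older's inequality,
$$
\|\nu\|_{n'}\le(Mq^{d-n})^{\frac1n}q^{\frac{d-1}{n'}}\|f\|^2_{L^{2n'}(S,d\sigma)}.
$$
We insert this in Corollary \ref{c:nu} and use $(fd\sigma)^\lor=q^{1-d}u$. The powers of $q$ cancel, leaving
\begin{equation}\label{e:diag}
\|(fd\sigma)^\lor\|_{L^{2n'}(V)}\ll M^{\frac1{2n}}\|f\|_{L^{2n'}(S,d\sigma)}.
\end{equation}
With $n=d$ and $\pi$ the identity, this is (ii).

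In (i), the cone over the Gauss image has dimension $n$, so some $n$ coordinates are algebraically independent on it. Let $\pi$ be the projection to these coordinates. Then $\theta$ is a dominant rational map from the hypersurface to $\PP^{n-1}$. Let $S'$ be the set of points where $\pi\nabla P=0$, or where the fibre of $\theta$ has local dimension greater than $d-n$. Over $\bar F$ this is a proper closed subset of the hypersurface, of degree $O(1)$ by quantifier elimination. A variety of dimension $j$ and degree $O(1)$ has $O(q^j)$ points over $F$. Hence $|S'|\ll q^{d-2}$, and off $S'$ each direction is taken $O(q^{d-n})$ times. Thus \eqref{e:diag} handles $f1_{S\setminus S'}$, while
$$
\|(f1_{S'}d\sigma)^\lor\|_{2n'}\le\|(f1_{S'}d\sigma)^\lor\|_2\le q^{1-\frac d2}|S'|^{\frac12}\|f\|_\infty\ll\|f\|_\infty.
$$
Finally, $|S|\sim q^{d-1}$ for large $q$ by the Lang--Weil estimate, so the necessary condition from the introduction applies.
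\end{proof}

\subsection{Proof of Lemma \ref{l:dir}}
By homogeneity let $A=1$, and replace $w$ by $w1_{\{w\ge1\}}$, which we may assume is nonzero. Put $\delta=\lfloor K\rfloor$. Let $\mathcal Q$ be the space of polynomials over $\bar F$ in $n$ variables, of degree at most $\delta$, which vanish to order at least $w(x)$ at each $x\in F^n$. Let $\Omega$ be the set of directions at which the degree $\delta$ part of every member of $\mathcal Q$ vanishes.

The field $\bar F$ is infinite, so a single $Q\in\mathcal Q$ has its degree $\delta$ part nonzero at all directions outside $\Omega$. Theorem \ref{t:bezout}, applied to $Q\circ\pi$, gives the bound for $u_{\Omega'}$.

To bound $|\Omega|$, note that the leading form of every nonzero $Q\in\mathcal Q$ vanishes on $\Omega$. Indeed, we can raise the degree of $Q$ to $\delta$ by multiplying by a power of any linear form. Let $R=\lfloor(K/(C\|w\|_n))^n\rfloor\ge1$. A random choice gives $\gamma_1,\ldots,\gamma_R\in GL_n(F)$ with
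$$
\Big|\bigcup_i\gamma_i\Omega\Big|\ge\tfrac12\min\big(R|\Omega|,\,q^{n-1}\big).
$$
The requirement that $Q\circ\gamma_i\in\mathcal Q$ for all $i$ imposes at most $R\sum_x(2w(x))^n\le K^n/n!$ linear conditions on a polynomial of degree at most $\delta$. Such a polynomial has more than $K^n/n!$ coefficients, so there is a nonzero solution $Q$. Its leading form vanishes on $\bigcup_i\gamma_i\Omega$. By the Schwartz--Zippel lemma, it vanishes in at most $2Kq^{n-2}\le q^{n-1}/4$ directions. Hence $R|\Omega|\le4Kq^{n-2}$, as required. \qed

\section{Proof of Theorem \ref{t:bezout}}

The source of the inequality \eqref{e:bezout} is the following statement. Here $K^0(Y)$ is the Grothendieck group of vector bundles, or equivalently of perfect complexes, on a projective variety $Y$.

\begin{lemma}\label{l:sign}
Let $Y$ be an integral projective variety of dimension $2k\ge4$, possibly singular. Let $\alpha\in H^{2k}(Y)$ be the $k$-th Chern character of an element of $K^0(Y)\otimes\QQ$. If $\alpha$ restricts to zero on some ample effective Cartier divisor, then
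$$
(-1)^k\int_Y\alpha^2\ge0.
$$
\end{lemma}

The lemma is proved in the next subsection.

\begin{proof}[Proof of Theorem \ref{t:bezout}]
We may assume that $\delta\ge1$. Let $\Lambda=\{\xi\in S:Q_\tp(\nabla P(\xi))\ne0\}$. Take a function $\phi:\Lambda\times F\to\QQ$ with $\sum_c\phi(\xi,c)=0$ for each $\xi$, and put
$$
\Phi(x,b)=\sum_{\xi\in\Lambda}\phi(\xi,b-\xi\cdot x),\qquad x\in V,\ b\in F.
$$
We shall prove that
\begin{equation}\label{e:radon}
\sum_{x\in V}\Big(\frac{m\delta}q-\mult_xQ\Big)\sum_{b\in F}|\Phi(x,b)|^2\ge0.
\end{equation}
This extends to real $\phi$ by continuity, and then to complex $\phi$. The choice $\phi(\xi,c)=f(\xi)e(-c)$ gives $\Phi(x,b)=e(-b)u(x)$, and hence \eqref{e:bezout}.

\emph{The variety.} We work in $\PP^{3d+2}$ over $\bar F$. To imitate a weighted projective space, we give names to powers of the $3d+3$ homogeneous coordinates. Let $x_1,\ldots,x_d,z,v$ be the $m$-th powers of $d+2$ of them, let $\eta_1,\ldots,\eta_d,s$ be the $q$-th powers of another $d+1$, and let $y_1,\ldots,y_d$ be the $q(m-1)$-th powers of the rest. Put $P^h(\eta,s)=s^mP(\eta/s)$ and $Q^h=z^\delta Q(x/z)$. Let $U$ be the scheme defined by the following equations of degree $qm$:
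\begin{equation}\label{e:U}
x_i^q-x_iz^{q-1}=sy_i\quad(1\le i\le d),\qquad v^q-vz^{q-1}=y\cdot\eta+P^h(\eta,s).
\end{equation}
They are monic in the $x_i$ and $v$. So $U$ is a complete intersection of dimension $2d+1$, finite over the projective space of the other coordinates. On each component of $U$, in the chart $z=1$, the functions $x_1,\ldots,x_d,s$ are algebraically independent.

For $o\in V$ let $E_o\subset U$ be given by $s=0$, $x=oz$. It is a complete intersection of dimension $2d$, with no component in $\{z=0\}$. Since $x_i^q-x_iz^{q-1}=\prod_{c\in F}(x_i-cz)$, we have an equality of cycles
\begin{equation}\label{e:divs}
[\dv s]=\sum_{o\in V}[E_o].
\end{equation}
Near the points of $E_o$ with $z\ne0$, each $x_i-o_iz$ is a multiple of $s$, by \eqref{e:U}. There $Q^h$ is therefore a multiple of $s^{\mult_oQ}$, and so the cycle
\begin{equation}\label{e:eff}
[\dv Q^h]-\sum_{o\in V}\mult_oQ\,[E_o]
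\end{equation}
is effective.

\emph{The class.} Let $\xi\in\Lambda$ and $c\in F$. As $P(\xi)=0$, we can write $P^h=\sum_j(\eta_j-s\xi_j)g_j$, where the $g_j(\eta,s)$ are forms of degree $m-1$, depending on $\xi$, with $g_j(s\xi,s)=s^{m-1}\partial_jP(\xi)$. Put
$$
A_0=v-\xi\cdot x-cz,\quad B_0=z^{q-1}-A_0^{q-1},\qquad A_j=\eta_j-s\xi_j,\quad B_j=y_j+g_j\quad(1\le j\le d).
$$
Since $\xi$ and $c$ are fixed by the $q$-th power map, \eqref{e:U} gives $\sum_{j=0}^dA_jB_j=0$ on $U$. In other words, with $\mathcal E=\OO(-m)\oplus\OO(-q)^d$, the maps $B:\OO(-qm)\to\mathcal E$ and $A:\mathcal E\to\OO$ compose to zero.

At a common zero of $A$ and $B$ we have
$$
z=0,\quad\eta=s\xi,\quad y=-s^{m-1}\nabla P(\xi),\quad x_i^q=-s^m\partial_iP(\xi),\quad v=\xi\cdot x.
$$
There are finitely many such points. At each of them $s\ne0$, since otherwise all coordinates would vanish. So $x$ is a nonzero multiple of $\nabla P(\xi)\in F^d$, and $Q^h=Q_\tp(x)\neq0$. Let $U^\circ$ be $U$ with these points removed, for all $\xi$ and $c$. It contains both $\dv s$ and $\dv Q^h$.

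On $\{B\ne0\}$ we have the bundle $\mathcal E/B$ of rank $d$, and the Koszul complex of $A:\mathcal E/B\to\OO$. This complex is exact off the set $\{A=0\}$, which is closed in $U^\circ$ and contained in $\{B\neq0\}$. It therefore extends by zero to a perfect complex $\mathcal K_{\xi,c}$ on $U^\circ$. The class $\ch_d(\mathcal K_{\xi,c})$ is the top Chern class of $(\mathcal E/B)^\vee$, localised at the zeros of $A$ \cite[14.1, 18.1]{Ful}. Define
$$
\alpha=\sum_{\xi,c}\phi(\xi,c)\ch_d(\mathcal K_{\xi,c}).
$$
On $\{z=0\}$ the complex $\mathcal K_{\xi,c}$ does not depend on $c$, so $\alpha$ vanishes there. We apply Lemma \ref{l:sign} to each component of \eqref{e:eff} not contained in $\{z=0\}$; the other components contribute zero. This gives
\begin{equation}\label{e:ineq}
(-1)^d\Big(\int_{\dv Q^h}\alpha^2-\sum_o\mult_oQ\int_{E_o}\alpha^2\Big)\ge0.
\end{equation}
The forms $(Q^h)^q$ and $s^{m\delta}$ have the same degree, and span a flat pencil of divisors on $U$. The members contained in $U^\circ$ are parametrised by an open subset of $\PP^1$, so $\alpha^2$ has the same integral over all of them. With \eqref{e:divs} this gives
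\begin{equation}\label{e:pencil}
\int_{\dv Q^h}\alpha^2=\frac{m\delta}q\sum_o\int_{E_o}\alpha^2.
\end{equation}

\emph{The integral over $E_o$.} Take two pairs $(\xi,c)$ and $(\xi',c')$, and put $b=\xi\cdot o+c$, $b'=\xi'\cdot o+c'$. On $E_o$ the map $A$ of the first pair vanishes along
$$
Z_b=\{s=0,\ x=oz,\ \eta=0,\ v=bz\}.
$$
This is a complete intersection of dimension $d$ and degree $\Delta=(qm)^{d+1}$, so $\ch_d(\mathcal K_{\xi,c})\cap[E_o]=[Z_b]$. We now restrict the second complex to $Z_b$. Let $R_j$ be the coefficient of $h^j$ in $(1+qh)^d/(1+qmh)$.

If $b'=b$, its maps become $A=0$ and $B=(z^{q-1},y)$. The intersection number is then the degree of $c_d((\mathcal E/B)^\vee)$, which is $(R_d+mR_{d-1})\Delta$.

If $b'\ne b$, they become $A=((b-b')z,0)$ and $B=(0,y)$. Near $\{z=0\}$ we then have $\mathcal E/B=\OO(-m)\oplus(\OO(-q)^d/y)$, and the intersection number is $mR_{d-1}\Delta$.

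Now $R_d=(q-qm)^d$ by the binomial theorem, and $\sum_b\Phi(o,b)=0$. Therefore
$$
\int_{E_o}\alpha^2=(-1)^d\big(q(m-1)\big)^d\Delta\sum_{b\in F}\Phi(o,b)^2.
$$
Together with \eqref{e:ineq} and \eqref{e:pencil}, this proves \eqref{e:radon}.
\end{proof}

\subsection{Proof of Lemma \ref{l:sign}}

The notation in this subsection is independent of the above. We represent $\alpha$ by a degeneracy locus, as in Kleiman \cite{Kl}, and pass a nodal hypersurface through it, as in Thomas \cite{Th}. This leads to a conic bundle over $Y$ on which an effective divisor acts on a certain class by a scalar $\mu$, of the same sign as $(-1)^k\int\alpha^2$. If the divisor moved freely, a negative $\mu$ would contradict hard Lefschetz; this way of finding a sign goes back to Bloch and Gieseker \cite{BG}. The divisor is in fact rigid. The point of Step 4 is that the sum of its copies on an $N$-fold fibre product can be moved, at a cost which does not grow with $N$.

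\emph{Step 1: a nodal hypersurface.} Let $H_0$ be the line bundle of the given divisor. Applying a polynomial in an Adams operation and clearing denominators, we find an element of $K^0(Y)$ whose total Chern character is a nonzero multiple of $\alpha$. Its $k$-th Chern class is also a nonzero multiple of $\alpha$. We can write this element as a vector bundle minus a sum of powers of $H_0$. Twist the bundle by a high power of $H_0$ and rescale $\alpha$. We obtain a bundle $E$ of rank $r\ge k$, whose sections generate its $1$-jets, such that
$$
c_k(E)=\alpha+H_0\gamma_0,\qquad\int_Yc_k(E)H_0^k>0,
$$
where $\gamma_0$ is a rational polynomial in Chern classes. Put $\rho=r-k+1$, $H=H_0^t$ and $\gamma=\gamma_0/t$. The integer $t$ will be taken large. In particular, $H$ is very ample and the sections of $E'=(\wedge^\rho E)^\vee\otimes H^2$ generate its $1$-jets. Note that $H\alpha=0$.

Let $A\in|H|$ be $t$ times the given divisor. With a general member of $|H|$ it spans a pencil $(A_\tau)_{\tau\in\PP^1}$, whose base locus $B$ has dimension $2k-2$. The restrictions $\alpha|_{A_\tau}$ form a section of a constructible sheaf on $\PP^1$. It vanishes at one point, and hence on an open set. So there is a finite set $\Sigma$ such that
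\begin{equation}\label{e:van}
\alpha|_{A_\tau}=0\quad(\tau\notin\Sigma),\qquad\alpha|_B=0.
\end{equation}

Let $\mathcal G=H^0(E)^\rho\times H^0(E')$, with function field $K$ and generic point $(s_1,\ldots,s_\rho,\psi)$. From now on we work over $\bar K$. Put
$$
g=\psi(s_1\wedge\ldots\wedge s_\rho),\qquad D=\{g=0\}\in|H^2|,\qquad Z=\{s_1\wedge\ldots\wedge s_\rho=0\}\subset D.
$$
These are pulled back from universal loci in the total space of $E^\rho\oplus E'$, over which $Y\times\mathcal G$ is an affine space bundle. The locus where the $s_i$ have rank at most $\rho-2$ has codimension $2k+2$ or is empty. So the generic section misses it, and we discard it. The universal $Z$ is then smooth over $Y$, of codimension $k$ and class $c_k(E)$. Near it we can write $g=\sum_{i=1}^kz_iz_i'$, where the $z_i$ define $Z$, and $z,z'$ are part of a system of fibre coordinates. The universal $D$ is smooth over $Y$ away from the locus $z=z'=0$, which is irreducible of codimension $2k$.

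The generic section meets this last locus in a finite set $\Xi$, and the Galois group of $K$ permutes $\Xi$ transitively. By a dimension count, $\Xi$ avoids $A$ and the singular locus of $Y$. By the condition on jets, $z,z'$ are \'etale coordinates at each point of $\Xi$, so $D$ has an ordinary double point there.

Put $D^\circ=D\setminus\Xi$. The Gysin maps of the divisors $D^\circ\subset Y\setminus\Xi$ and $D\cap B\subset B$ are isomorphisms. Indeed, fact (b) applies to the universal divisors, which are smooth over $Y$ and over $B$ respectively. Passage to the geometric generic fibre is a limit of \'etale and radicial base changes, and so preserves the conclusion.

By pullback from the universal loci we have classes $[Z]\in H^{2k}_Z(Y)$ and $\zeta_Z\in H^{2k-2}(D^\circ)$, those of $Z$ in $Y$ and in $D^\circ$. Define
$$
\tilde\zeta=[Z]-\tfrac12[D]\gamma\in H_D^{2k}(Y),\qquad\zeta=\zeta_Z-\tfrac12\gamma\in H^{2k-2}(D^\circ).
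$$
Then $\tilde\zeta$ maps to $\alpha$ in $H^{2k}(Y)$, and off $\Xi$ it is the Gysin image of $\zeta$.

\emph{Step 2: a linear relation on $D$.} The varieties $Y\setminus D$ and $B\setminus D$ are affine. By (a), the maps
$$
H_D^{2k+2}(Y)\to H^{2k+2}(Y),\qquad H^{2k}_{D\cap B}(B)\to H^{2k}(B)
$$
are injective. Hence $H\tilde\zeta=0$ and $\tilde\zeta|_B=0$. The Gysin isomorphisms now give
\begin{equation}\label{e:zeta}
\alpha|_{D^\circ}=2H\zeta=0,\qquad\zeta|_{D\cap B}=0.
\end{equation}
Since $A$ misses $\Xi$, the Gysin image of $\zeta|_{A\cap D}$ is a class $\beta\in H^{2k}(D)$, and it extends $H\zeta$. By \eqref{e:zeta}, both $\alpha|_D$ and $\beta$ lie in the image of $\bigoplus_{p\in\Xi}H^{2k}_{\{p\}}(D)$. Each summand is isomorphic to the primitive middle cohomology of a smooth quadric of dimension $2k-2$. So it is a line, on which the stabiliser of $p$ acts by $\pm1$. The Galois group thus acts on the sum through a finite group, permuting the lines transitively. It follows that the invariants in the image have dimension at most one. Both $\alpha|_D$ and $\beta$ are invariant.

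To compare them, we multiply by $\tilde\zeta$ and integrate over $Y$. For $\alpha|_D$ we get $\int_Y\alpha^2$, and for $\beta$ we get $c=\int_{A\cap D}\zeta^2$. Let $\mathcal N$ be the pullback to $Z$ of the normal bundle of the universal $Z$. The normal bundle inside $D^\circ$ is the kernel of $dg:\mathcal N\to H^2$. As $\int_{A\cap D}\zeta\gamma=\int_YH\alpha\gamma=0$, the self-intersection formula gives
$$
c=\int_{A\cap D}\zeta\,\zeta_Z=\int_ZH\Big(\sum_{j=0}^{k-1}(-2H)^jc_{k-1-j}(\mathcal N)-\tfrac12\gamma\Big).
$$
Neither $Z$ nor $\mathcal N$ depends on $t$. So $c$ is a rational polynomial in $t$, with leading term $(-2)^{k-1}t^k\int c_k(E)H_0^k$. Fix $t$ so large that $(-1)^{k-1}c>0$. Then $\beta\neq0$, and
\begin{equation}\label{e:rel}
\alpha|_D=-2\mu\beta,\qquad\text{where}\quad\mu=\frac{(-1)^k}{2|c|}\int_Y\alpha^2\in\QQ.
\end{equation}
We have to show that $\mu\ge0$.

\emph{Step 3: a conic bundle.} Consider the $\PP^2$-bundle over $Y$ with coordinates $u_0,u_1,u_2$, where $u_1,u_2$ are sections of $\OO(1)$ and $u_0$ is a section of $\OO(1)\otimes H^{-1}$. Let $\pi:W\to Y$ be the conic bundle
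$$
u_1u_2=g\,u_0^2.
$$
For $i=1,2$ let $T_i=\{u_0=u_i=0\}$ and $L_i=\{g=u_i=0\}$. The $T_i$ are disjoint sections of $\pi$, and the $L_i$ are $\PP^1$-bundles over $D$. All four are Cartier divisors, with
$$
\dv u_0=T_1+T_2,\qquad\dv u_i=2T_i+L_i.
$$
Put $T=T_1+T_2$. The bundle $\OO(1)=T+H$ is globally generated, and $L_1-L_2=-2(T_1-T_2)$ in cohomology.

For a class $x$ on $D$ or on $D^\circ$, let $\Theta(x)$ be the Gysin image of $\pi^*x$ from $L_1$, minus that from $L_2$. Put $a=\Theta(\zeta)$, a class of degree $2k$ on $W\setminus\pi^{-1}\Xi$.

Over a neighbourhood of $\Xi$, the variety $W$ is smooth except for one ordinary double point above each point of $\Xi$. Let $\hat W$ be the blow-up of these points. Over that neighbourhood $\hat W$ is smooth, and $a$ is the class of an algebraic cycle minus $\frac12\gamma(L_1-L_2)$. Taking the closure of the cycle and using the Mayer--Vietoris sequence, we extend $a$ to $\hat W$. The centres of the blow-up avoid $T$ and $\pi^{-1}A$. We claim that on $\hat W$
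\begin{equation}\label{e:a}
a|_{T_1}=\alpha,\quad a|_{T_2}=-\alpha,\quad a|_{\pi^{-1}B}=0,\qquad Ta=\mu Ha,\qquad\int Ha^2=-4c.
\end{equation}
The first two identities hold off $\Xi$, because $L_i$ cuts $T_i$ along $D$ and misses the other section. They then hold on all of $Y$, since removing smooth points does not change $H^{2k}(Y)$. The third follows from \eqref{e:zeta}. Computing on $\pi^{-1}A$ we find $Ha=\Theta(\beta)$, while
$$
Ta=(T_1-T_2)\,\pi^*\alpha=-\tfrac12(L_1-L_2)\,\pi^*\alpha=-\tfrac12\Theta(\alpha|_D).
$$
So the fourth identity follows from \eqref{e:rel}. The last one holds because $L_1-L_2$ has degree $-2$ on the fibres of $L_1\to D$, and degree $2$ on those of $L_2\to D$.

\emph{Step 4: fibre powers.} Suppose that $\mu<0$, and choose $N\ge3$ with $\varepsilon=-(N\mu+2)>0$. Choose automorphisms $\kappa_1,\ldots,\kappa_N$ of $\PP^1$ such that the sets $\Sigma_i=\kappa_i^{-1}\Sigma$ are pairwise disjoint. Consider
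$$
\{(w_1,\ldots,w_N,\tau)\in\hat W^N\times\PP^1:\ \pi(w_i)\in A_{\kappa_i(\tau)}\text{ for all }i\}.
$$
Let $a_i$, $H_i$, $\OO_i(1)$ be the pullbacks from the $i$-th factor, let $\varphi$ be the pullback of $\OO_{\PP^1}(1)$, and put $\mathbf a=a_1\cdots a_N$. By \eqref{e:a}, the integral of $\mathbf a^2$ over a general fibre of the projection to $\PP^1$ is $(-4c)^N\ne0$. So there is an irreducible component $X_0$, of dimension $2kN+1$ and dominating $\PP^1$, with
\begin{equation}\label{e:nonzero}
\int_{X_0}\varphi\,\mathbf a^2\ne0.
\end{equation}

On $X_0$, the two sections of $H_i$ that span the pencil are proportional to the homogeneous coordinates of $\kappa_i(\tau)$. The factor of proportionality is a section $e_i$ of $H_i\otimes\varphi^{-1}$, which vanishes exactly where $\pi(w_i)\in B$. As $a_i$ vanishes there, fact (b) gives $H_ia_i=\varphi a_i$. Let $f_i$ be the product of $e_i$ and the pullback of $u_0$ from the $i$-th factor. It is a nonzero section of $\OO_i(1)\otimes\varphi^{-1}$, and by \eqref{e:a} this bundle acts on $a_i$ as $\mu\varphi$ does. Hence
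\begin{equation}\label{e:L}
\mathcal L\,\mathbf a=(N\mu+2)\varphi\,\mathbf a,\qquad\text{where}\quad\mathcal L=\varphi^{2-N}\otimes\bigotimes_{i=1}^N\OO_i(1).
\end{equation}

Consider the linear system in $|\mathcal L|$ spanned by the products $h_jh_l\prod_{i\ne j,l}f_i$, where $j\ne l$ and $h_j,h_l$ are arbitrary sections of $\OO_j(1),\OO_l(1)$. At any of its base points at least three of the $f_i$ vanish. Blow up the base ideal and apply (c). We get a smooth projective $X$, generically finite over $X_0$, and an effective divisor $G$ lying over the base locus, such that $\lambda=\mathcal L(-G)$ is globally generated.

We claim that $\mathbf a$ restricts to zero on each irreducible component $G'$ of $G$. Say $f_1,f_2,f_3$ vanish on $G'$. For $i\le3$, the $i$-th projection then maps $G'$ into $T_1$, $T_2$ or $\pi^{-1}B$. By \eqref{e:van} and \eqref{e:a}, the class $a_i$ vanishes on every fibre of $G'\to\PP^1$ over a point outside $\Sigma_i$.

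Take a nonempty finite set $\Sigma'\supseteq\Sigma_1\cup\Sigma_2$ disjoint from $\Sigma_3$. Over the affine curve $\PP^1\setminus\Sigma'$, both $a_1$ and $a_2$ lie in the first step of the Leray filtration, by proper base change. Their product lies in the second step, which is zero by (a). So $a_1a_2|_{G'}$ comes from a class with support in the fibres over $\Sigma'$. On these fibres $a_3$ vanishes, and therefore $a_1a_2a_3|_{G'}=0$. This proves the claim.

By (b) it follows that $G\,\mathbf a=0$, and then \eqref{e:L} gives $(\lambda+\varepsilon\varphi)\mathbf a=0$ on $X$. Lemma \ref{l:HL} now contradicts \eqref{e:nonzero}. Hence $\mu\ge0$, which completes the proof of Lemma \ref{l:sign}. \qed

\subsection*{Final remark}
Theorem \ref{t:rest} finds the least target exponent $r$ when the Gauss map is nondegenerate. It does not always find the least input exponent $p$, which depends on the affine subspaces contained in $S$. For instance, for the paraboloid in $F^3$ with $-1$ not a square it gives $L^3\to L^3$, whereas Mockenhaupt and Tao predicted $L^2\to L^3$. Our argument makes no use of the absence of lines in $S$: frequencies with $Q_\tp(\nabla P(\xi))=0$ are controlled only through their number. To reach $L^2$ for a general hypersurface without lines, one would need a version of Theorem \ref{t:bezout} for these frequencies, whose complexes $\mathcal K_{\xi,c}$ are undefined at finitely many points of $\dv Q^h$.

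\end{document}
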